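# Rational functions whose orbits have infinite intersection share an iterate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two complex rational functions of degree at least two which have orbits with infinite intersection have a common iterate. This extends the theorem of Ghioca, Tucker and Zieve for polynomials and confirms a conjecture stated by Pakovich. More generally, we describe the intersection of any curve in $(\mathbb P^1)^r$ with a product of infinite orbits. The main step is a theorem on the genus of iterated preimages of curves. It also gives the conjectured extension to rational functions of the Zieve–Müller theorem on decompositions of iterates.

## 1. Introduction

We work over $\mathbb C$. We write $f^n$ for the $n$-th iterate of $f$, and $O_f(x)=\{f^n(x):n\ge0\}$. A rational function of degree $d\geq 2$ is *exceptional* if it is a Lattès map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d$ is the Chebyshev polynomial. This property is unchanged on passing to an iterate. "Genus" always means geometric genus.

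### Previous results

Ghioca, Tucker and Zieve [GTZ1, GTZ2] proved that nonlinear polynomials having orbits with infinite intersection share an iterate. They also described the intersection of a line with a product of polynomial orbits. Their proof uses Ritt's theory of polynomial decomposition, which has no full analogue for rational functions.

Pakovich [P1] states the conjecture that the common iterate theorem holds for all rational functions $f,g$ of degree at least two. He proves it in two cases:

* one of the maps is exceptional;
* both maps are *tame*, where $f$ is tame if $f(x)=f(y)$ has no component of genus $\le1$ other than the diagonal.

In general he shows that $\deg f$ and $\deg g$ must have the same prime divisors.

A recent preprint of Y. Zhang [Zh] establishes the one-parameter dynamical Mordell–Lang conjecture for split maps by $p$-adic methods. Combined with the height argument of [GTZ1, GTZ2, Sa], it gives the case where $\deg f$ and $\deg g$ have a common power. That reduction is unavailable for multiplicatively independent degrees, such as $6$ and $12$. We do not use [Zh].

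### New results

**Theorem 1.** *Let $f,g\in\mathbb C(z)$ have degree at least two, and let $x,y\in\mathbb P^1$. If $O_f(x)\cap O_g(y)$ is infinite, then $f^a=g^b$ for some $a,b\ge1$.*

Call an irreducible curve $C\subset\mathbb P^1\times\mathbb P^1$ *non-fibral* if both projections are nonconstant on it. Call it *weakly periodic* for $(f,g)$ if $(f^a\times g^b)(C)=C$ for some $a,b\ge1$. Theorem 1 is part (a) of the next theorem, applied to the diagonal.

**Theorem 2.** *Let $f,g,f_1,\dots,f_r$ be rational functions of degree at least two.*

*(a) A non-fibral irreducible curve having infinite intersection with $O_f(x)\times O_g(y)$ is weakly periodic for $(f,g)$.*

*(b) Let $C\subset(\mathbb P^1)^r$ be a curve, and suppose each $O_{f_i}(x_i)$ is infinite. Then*
$$\{\mathbf n\in\mathbb Z_{\ge0}^r:(f_1^{n_1}(x_1),\dots,f_r^{n_r}(x_r))\in C\}$$
*is a finite union of sets $\{\mathbf m+k\mathbf a:k\ge0\}$ with $\mathbf m,\mathbf a\in\mathbb Z_{\ge0}^r$.*

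These results rest on a geometric theorem.

**Theorem 3.** *Let $f,g$ have degree at least two and not both be exceptional. Let $C$ be a non-fibral irreducible curve that is not weakly periodic for $(f,g)$. Then, for all large $N$, every irreducible component of $(f^N\times g^N)^{-1}(C)$ has genus at least two.*

To my knowledge, Theorem 3 and the following consequences are new even when the degrees are equal.

**Corollary 4.** *Let $f,g$ be as in Theorem 3, and suppose they have no common iterate. Then there is $N$ with the following properties.*

*(a) For every finitely generated field $K\subset\mathbb C$ over which $f,g$ are defined, $f^N(\mathbb P^1(K))\cap g^N(\mathbb P^1(K))$ is finite. In particular, $\#(O_f(x)\cap O_g(y))$ is bounded independently of $x,y\in\mathbb P^1(K)$.*

*(b) No iterate of $f$ has the form $g^N\circ R$ with $R\in\mathbb C(z)$.*

**Theorem 5.** *For every $d\ge2$ there is $N(d)$ with the following property. Let $f$ be non-exceptional of degree $d$, and let $f^n=A\circ B$ with $A,B\in\mathbb C(z)$. Then there are $i,j\ge0$ and $A_0,B_0\in\mathbb C(z)$ such that*
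$$A=f^i\circ A_0,\qquad B=B_0\circ f^j,\qquad A_0\circ B_0=f^{n-i-j},\qquad 0\le n-i-j\le N(d).$$

Corollary 4(b) confirms the expectation in [P1, Remark 4.3]. Theorem 5 was proved for polynomials in [ZM] and for tame functions in [P1], where the extension to all non-exceptional functions is conjectured. Our constants are not explicit.

### The idea

Sano [Sa] determines the growth of heights along an orbit up to bounded factors, and uses this to synchronize two orbits that meet. For polynomials this synchronization goes back to [GTZ1, GTZ2]. Sano applies it mainly to étale maps, which in our situation do not occur.

For maps of degrees $d,e$, a meeting $f^m(x)=g^n(y)$ gives
$$e^n\hat h_g(y)=d^m\hat h_f(x)+O(1).$$
This relation between numbers does not rule out multiplicatively independent $d,e$.

We make an analogous comparison with the archimedean local heights, that is, the potentials of the equilibrium measures. We evaluate them along a *backward* orbit of entire curves. After synchronizing the two times and dividing by $e^n$, the bounded error disappears in the limit and leaves an identity between measures. Levin's rigidity theorem then forces $d^a=e^b$, and the exponential rate of decay of the error forces periodicity.

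The use of Faltings' theorem on preimage curves is taken from [P1], following the use of Siegel's theorem in [GTZ1]. Poincaré maps, Ahlfors' islands and Levin's theorem were combined by Dujardin, Favre and Gauthier [DFG] to study local symmetries of Julia sets. Lemmas 2.3 and 2.4 adapt arguments from that paper.

## 2. Tools from complex dynamics

We use standard facts about Julia sets and linearization, for which see [Mi1]. Convergence of holomorphic maps is always locally uniform.

### Equilibrium measures

Let $\omega$ be the Fubini–Study form of mass one, and let $f$ have degree $d\ge2$. Its equilibrium measure is $\mu_f=\omega+dd^cG_f$, with $G_f$ continuous. It has no atoms, its support is the Julia set $J_f$, and $f^*\mu_f=d\mu_f$.

For a holomorphic map $A$ from a connected Riemann surface to $\mathbb P^1$, put
$$A^*\mu_f=A^*\omega+dd^c(G_f\circ A).$$
This positive measure is functorial in $A$ and depends weakly continuously on $A$. It vanishes if $A$ is constant. Otherwise it has no atoms and its support is $A^{-1}(J_f)$. By Picard's theorem, it is nonzero for every nonconstant $A:\mathbb C\to\mathbb P^1$.

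### Periodic points

If $f^k(p)=p$ and $\lambda$ is the multiplier of $f^k$ at $p$, the *exponent* of $p$ is $\chi(p)=k^{-1}\log|\lambda|$. If $p$ is repelling, it has a *Poincaré map* $L:\mathbb C\to\mathbb P^1$, satisfying
$$L(0)=p,\qquad L'(0)\ne0,\qquad L(\lambda w)=f^k(L(w)).$$
It is unique up to scaling $w$, and does not change when $k$ is replaced by a multiple. Pullback by $w\mapsto\lambda w$ multiplies $L^*\mu_f$ by $d^k$.

Call a periodic point *free* if it is repelling and is not a critical value of any iterate of $f$. All but finitely many periodic points are free, because there are finitely many non-repelling cycles and each critical orbit contains at most one cycle.

We shall use the following fact.

**(P)** *If $L$ is a Poincaré map of $f$ and $z$ is free, there is $w\ne0$ with $L(w)=z$ and $L'(w)\neq0$.*

Indeed, let $\Delta$ be a disc about $0$ on which $L$ is injective. The open set $L(\Delta\setminus\{0\})$ meets $J_f$, so its image under $f^{kn}$ contains $J_f$ for large $n$. Now use $L(w)=f^{kn}(L(w/\lambda^n))$.

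### Two rigidity theorems

**Theorem 2.1** (Levin [Le]; see [DFG, Theorem 2.1]). *Let $f$ be non-exceptional, and let $U\subset \mathbb P^1$ be a connected open set meeting $J_f$. Suppose holomorphic maps $\tau_k:U\to\mathbb P^1$ converge to the identity and satisfy $\tau_k^*\mu_f=c_k\mu_f$ on $U$, with $c_k>0$. Then $\tau_k$ is the identity for all large $k$.*

Levin proves that a normal family of such local symmetries, with no constant limit, is finite. The statement above is a special case. His condition $\tau_k^{-1}(J_f)=J_f\cap U$ follows here by taking supports.

**Theorem 2.2** (Ji–Xie [JX]). *If all but finitely many periodic points of $f$ have the same exponent, then $f$ is exceptional.*

This is also contained in the stronger theorem of [JXZ] that the finite exponents of a non-exceptional map span an infinite-dimensional $\mathbb Q$-vector space.

### Compactness and isolation

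In the next two lemmas, $g$ is any rational function of degree at least two.

**Lemma 2.3.** *Let $M_k:\mathbb C\to\mathbb P^1$ be holomorphic, and suppose $M_k^*\mu_g$ converges weakly to a locally finite measure $\nu$ without atoms. Then $(M_k)$ is normal, and every limit $M$ satisfies $M^*\mu_g=\nu$.*

*Proof.* Suppose the family is not normal. Along a subsequence, Zalcman's lemma gives $z_k\to z_0\in\mathbb C$ and $r_k\to0$ such that $M_k(z_k+r_kw)$ converges to a nonconstant map $H:\mathbb C\to\mathbb P^1$. For all $R,\varepsilon>0$,
$$H^*\mu_g(D(0,R))\le\limsup_k M_k^*\mu_g\big(\overline{D(z_0,\varepsilon)}\big)\le\nu\big(\overline{D(z_0,\varepsilon)}\big).$$
Letting $\varepsilon\to0$ gives $H^*\mu_g=0$, a contradiction. The last assertion is continuity of pullback. ∎

**Lemma 2.4.** *Let $f$ be non-exceptional, let $L$ be a Poincaré map of $f$, and put $\nu=L^*\mu_f$. Suppose $M_k\to M$ are holomorphic maps $\mathbb C\to\mathbb P^1$ with $M_k^*\mu_g=c_k\nu$ and $M^*\mu_g=c\nu$, where $c_k,c>0$. Then $M_k=M$ for all large $k$.*

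*Proof.* The map $M$ is nonconstant, and the support of $\nu$ is nonempty and has no isolated points. Choose discs $V'\Subset V$, centred at a point of this support, such that $L$ and $M$ are injective on $V$. For large $k$, the maps
$$\tau_k=L\circ(M|_V)^{-1}\circ M_k\circ(L|_{V'})^{-1}$$
are defined on $L(V')$. They converge to the identity and satisfy $\tau_k^*\mu_f=(c_k/c)\mu_f$. Apply Theorem 2.1 and the identity theorem. ∎

## 3. Choosing two periodic points

**Lemma 3.1.** *A non-exceptional map $f$ has free periodic points $p,p'$ such that:*

1. *$\chi(p)<\chi(p')$;*
2. *if $L$ is a Poincaré map at $p$, then $L^*\mu_f$ is not invariant under $w\mapsto\zeta w$ for any root of unity $\zeta\ne1$.*

*Proof.* By Theorem 2.2, there are free points $p_0,p'$ with $\chi(p_0)<\chi(p')$. Passing to an iterate, assume that $p_0$ is fixed, with multiplier $\lambda_0$ and Poincaré map $L_0$. We use the classical construction of periodic points near a homoclinic orbit; compare [JX].

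By (P), $L_0$ takes the value $p_0$ without ramification at some nonzero point. So there is a disc $\Delta$ about $0$ on which $L_0$ is injective, and a univalent, nowhere vanishing function $\theta$ on a neighbourhood of $\overline\Delta$, such that $L_0\circ\theta=L_0$.

For large $k$, the function $\theta_k=\lambda_0^{-k}\theta$ maps $\Delta$ into $\frac12\Delta$. It therefore has a fixed point $a_k$ attracting all of $\Delta$. We have $a_k\ne0$ and $a_k\to0$. Since
$$f^k\circ L_0\circ\theta_k=L_0,$$
the point $p_k=L_0(a_k)$ is fixed by $f^k$, with multiplier $\Lambda_k=\lambda_0^k/\theta'(a_k)$. Thus $p_k\to p_0$, $p_k\ne p_0$ and $\chi(p_k)\to\chi(p_0)$. For large $k$, the point $p_k$ is therefore free and $\chi(p_k)<\chi(p')$.

The Koenigs function $K_k=\lim_{j\to\infty}\Lambda_k^j(\theta_k^j-a_k)$ is univalent on $\Delta$ and satisfies
$$K_k(a_k)=0,\qquad K_k'(a_k)=1,\qquad K_k\circ\theta_k=K_k/\Lambda_k.$$
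Hence $L_0\circ K_k^{-1}$ is the germ of a Poincaré map $L_k$ at $p_k$, and $L_k\circ K_k=L_0$ on $\Delta$.

Suppose (2) fails at $p_k$ for infinitely many $k$. Replacing each root of unity by a suitable power, we find $\zeta_k$ preserving $L_k^*\mu_f$ with $\operatorname{Re}\zeta_k\le0$. By Koebe's distortion theorem we can pass to a subsequence along which $K_k$ converges to a univalent function $K$ with $K(0)=0$, and $\zeta_k\to\zeta\ne1$.

The maps $R_k=K_k^{-1}\circ(\zeta_kK_k)$ are then defined on a fixed neighbourhood of $0$. They preserve $L_0^*\mu_f$ and converge to $R=K^{-1}\circ(\zeta K)$, which also preserves this measure. Apply Theorem 2.1 to $R^{-1}\circ R_k$, conjugated by $L_0$. It gives $R_k=R$ for large $k$.

So $R$ fixes the nonzero points $a_k\to0$. This is impossible, because $R'(0)=\zeta\ne1$. We may therefore take $p=p_k$ for any sufficiently large $k$. ∎

## 4. Proof of Theorem 3

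Each component of $(f^m\times g^n)^{-1}(C)$ maps onto a component of $(f^{m'}\times g^{n'})^{-1}(C)$ whenever $m'\le m$ and $n'\le n$. Genus does not increase under a dominant map of curves. So if the conclusion of Theorem 3 fails, the following holds:

**(G)** *For all $m,n\ge0$, the curve $(f^m\times g^n)^{-1}(C)$ has a component of genus at most one.*

We assume (G) and prove that $C$ is weakly periodic. We may replace $f$ and $g$ by iterates, independently of each other. By symmetry, assume $f$ is non-exceptional.

Choose $p,p'$ as in Lemma 3.1, and replace $f$ by an iterate fixing both. Their multipliers satisfy
$$1<|\lambda|<|\lambda'|.$$
Let $L$ be a Poincaré map at $p$. Put $\nu=L^*\mu_f$, $d=\deg f$ and $e=\deg g$.

### Step 1. A backward orbit of entire curves

*There are holomorphic maps $B_n:\mathbb C\to\mathbb P^1$, for $n\ge0$, such that*
$$(L(w),B_0(w))\in C\quad\text{for all }w,\qquad g\circ B_{n+1}=B_n.\tag{1}$$

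The map $f^3$ has degree at least $8$, and $p$ is not one of its critical values. So on a small disc $D$ about $p$ it has five inverse branches $\phi_1,\dots,\phi_5$ with disjoint images $D_1,\dots,D_5$.

Fix $m\ge0$. Let $Y$ be the normalization of a component of genus at most one of $(f^{m+3}\times g^{m+3})^{-1}(C)$. Let $\pi_1,\pi_2:Y\to\mathbb P^1$ be its projections, and put $\delta=\deg\pi_1$. By Riemann–Hurwitz, the total ramification of $\pi_1$ is at most $2\delta$.

We claim that $\pi_1$ has a holomorphic section over some $D_i$. This is the algebraic form of Ahlfors' five islands theorem. If there were no such section, every component $W$ of every $\pi_1^{-1}(D_i)$ would have degree $k\ge2$ over $D_i$. Since $W$ has Euler characteristic at most one, it would carry ramification at least $k-1\ge k/2$. The total ramification would then be at least $5\delta/2$, a contradiction.

Let $s$ be a section over $D_i$, and put $\sigma_m=g^3\circ\pi_2\circ s\circ\phi_i$. Then
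$$(f^m(z),g^m(\sigma_m(z)))\in C\qquad(z\in D).$$
Choose $\varepsilon>0$ with $L(D(0,\varepsilon))\subset D$. For $0\le n\le m$ and $|w|<\varepsilon|\lambda|^m$, define
$$B_{m,n}(w)=g^{m-n}\big(\sigma_m(L(w/\lambda^m))\big).$$
The pair $(L,B_{m,n})$ takes values in the curve $(\mathrm{id}\times g^n)^{-1}(C)$, whose first projection is finite. So, for fixed $n$, only finitely many germs at $0$ occur among the $B_{m,n}$.

A diagonal argument gives $m_j\to\infty$ such that, for every $n$, the germ of $B_{m_j,n}$ is eventually independent of $j$. The domains exhaust $\mathbb C$, so these germs extend to maps $B_n$ on $\mathbb C$. They satisfy (1).

### Step 2. Comparison of local heights

Let $X$ be the normalization of $C$, with projections $u,v$, and put $\kappa=\deg v/\deg u>0$. The smooth form $v^*\omega-\kappa u^*\omega$ has integral zero, so it is $dd^c$ of a smooth function. Hence
$$v^*\mu_g=\kappa\,u^*\mu_f+dd^c\varphi$$
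for a continuous function $\varphi$ on the compact surface $X$.

The nonconstant map $(L,B_0)$ lifts to a holomorphic map $\ell:\mathbb C\to X$. Pulling back by $\ell$ and using $B_0=g^n\circ B_n$, we get
$$e^nB_n^*\mu_g=\kappa\nu+dd^c\psi,\tag{2}$$
where $\psi=\varphi\circ\ell$ is **bounded on all of $\mathbb C$**.

### Step 3. The degrees have a common power

Put
$$m(n)=\Big\lfloor n\frac{\log e}{\log d}\Big\rfloor,\qquad c_n=\kappa\frac{d^{m(n)}}{e^n},\qquad M_n(w)=B_n(\lambda^{m(n)}w).$$
Pulling (2) back by $w\mapsto\lambda^{m(n)}w$ gives
$$M_n^*\mu_g=c_n\nu+dd^c\psi_n,\qquad \sup_{\mathbb C}|\psi_n|=O(e^{-n}).\tag{3}$$

Suppose $\log e/\log d$ is irrational. Then every $c\in[\kappa/d,\kappa]$ is a subsequential limit of $(c_n)$. By (3) and Lemma 2.3, for each such $c$ there is a holomorphic map $M^{(c)}:\mathbb C\to\mathbb P^1$ with $(M^{(c)})^*\mu_g=c\nu$.

Take a convergent sequence of distinct values of $c$. By Lemma 2.3, a subsequence of the corresponding maps converges. By Lemma 2.4, it is eventually constant. This is impossible, since the measures $c\nu$ are distinct.

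Thus $d^a=e^b$ for some $a,b\ge1$. Replace $f,g$ by $f^a,g^b$, and accordingly $\lambda,\lambda',B_n$ by $\lambda^a,(\lambda')^a,B_{bn}$. From now on,
$$d=e,\qquad c_n=\kappa,\qquad M_n(w)=B_n(\lambda^nw).$$

### Step 4. The curve $B_0$ is a translate of a Poincaré map

On the metrizable space of holomorphic maps $\mathbb C\to\mathbb P^1$, define the continuous operator
$$(TM)(w)=g(M(w/\lambda)).$$
By (1), $TM_{n+1}=M_n$.

By (3) and Lemma 2.3, the sequence $(M_n)$ is relatively compact, and each of its limit points $M$ satisfies $M^*\mu_g=\kappa\nu$. The set $\Omega$ of limit points is compact, and it is discrete by Lemma 2.4. Hence it is finite.

The relation $TM_{n+1}=M_n$ and relative compactness give $T(\Omega)=\Omega$. So some power $T^t$ with $t\ge1$ is the identity on $\Omega$. Replace $f,g$ by $f^t,g^t$. This replaces $M_n$ by $M_{tn}$ and $T$ by $T^t$, and every limit point is now fixed by $T$. It follows that
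$$\operatorname{dist}(M_{n+1},M_n)=\operatorname{dist}(M_{n+1},TM_{n+1})\longrightarrow0.$$
A relatively compact sequence with this property and finitely many limit points converges. Its limit $M$ satisfies
$$M(\lambda w)=g(M(w)),\qquad M^*\mu_g=\kappa\nu.\tag{4}$$

In particular $M$ is nonconstant. Let $r$ be its local degree at $0$. Comparing leading terms in (4) shows that $q=M(0)$ is a fixed point of $g$ with multiplier $\lambda^r$, so $q$ is repelling. Let $P$ be a Poincaré map of $g$ at $q$.

The germ $H=P^{-1}\circ M$ satisfies $H(\lambda w)=\lambda^rH(w)$, so it is a multiple of $w^r$. Thus $M$, and by (4) also $\nu$, is invariant under the $r$-th roots of unity. Lemma 3.1(2) gives $r=1$.

Choose $\rho>0$ such that $M$ is injective on $D(0,2|\lambda|\rho)$. For large $n$, the maps
$$H_n=M^{-1}\circ M_n:D(0,\rho)\to D(0,2\rho)$$
are defined and converge to the identity. From $M_n=TM_{n+1}$ and (4) we obtain $H_n(w)=\lambda H_{n+1}(w/\lambda)$.

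Writing $H_n=\sum_jh_{n,j}w^j$, this says $h_{n+1,j}=\lambda^{j-1}h_{n,j}$. Convergence to the identity forces $h_{n,j}=0$ for $j\ge2$, and $h_{n,1}=1$. Also $h_{n,0}=\beta\lambda^{-n}$ for a constant $\beta$. By the identity theorem,
$$M_n(w)=M(w+\beta\lambda^{-n})\tag{5}$$
on $\mathbb C$ for large $n$. Applying $T^n$ gives
$$B_0(w)=M(w+\beta).\tag{6}$$

### Step 5. The translation is zero

Suppose $\beta\ne0$. Put $\beta_n=\beta\lambda^{-n}$ and $\tau_n(w)=w+\beta_n$. By (3), (4) and (5), for large $n$,
$$\tau_n^*\nu=\nu+\kappa^{-1}dd^c\psi_n,\qquad\sup|\psi_n|=O(d^{-n}).\tag{7}$$
We magnify this approximate symmetry at the more strongly repelling point $p'$.

By (P), choose $w'$ with $L(w')=p'$ and $L'(w')\ne0$. Normalize a Poincaré map $Q$ of $f$ at $p'$ so that the germ $h=Q^{-1}\circ L$ at $w'$ satisfies $h(w')=0$ and $h'(w')=1$.

For large $n$, let $j=j(n)$ be the integer with $1\le|(\lambda')^j\beta_n|<|\lambda'|$. Then
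$$j=n\frac{\log|\lambda|}{\log|\lambda'|}+O(1),$$
so $j\to\infty$ and $d^{j-n}\to0$. Pass to a subsequence along which $(\lambda')^j\beta_n\to\gamma\ne0$.

Define
$$E_n(z)=h^{-1}\big(z/(\lambda')^j\big),\qquad Q_n=f^j\circ L\circ\tau_n\circ E_n.$$
These maps are defined on discs exhausting $\mathbb C$. We have $E_n\to w'$ and $f^j\circ L\circ E_n=Q$.

On any compact set, for large $n$, we have $Q_n(z)=Q\big((\lambda')^jh(E_n(z)+\beta_n)\big)$, and
$$(\lambda')^jh(E_n(z)+\beta_n)=z+(\lambda')^j\beta_n\int_0^1h'(E_n(z)+t\beta_n)\,dt\longrightarrow z+\gamma.$$
Thus $Q_n(z)\to Q(z+\gamma)$. On the other hand, (7) gives
$$Q_n^*\mu_f=d^jE_n^*\tau_n^*\nu=Q^*\mu_f+\kappa^{-1}dd^c\big(d^j\,\psi_n\circ E_n\big).$$
The function in the last term is uniformly $O(d^{j-n})$, so it tends to zero. Hence $Q^*\mu_f$ is invariant under translation by $\gamma$.

Pullback by $z\mapsto\lambda'z$ multiplies $Q^*\mu_f$ by $d$. So this measure is also invariant under translation by $\gamma/(\lambda')^k$, for every $k\ge0$. Apply Lemma 2.4, with $g=f$ and the Poincaré map $Q$, to the maps $Q(z+\gamma/(\lambda')^k)\to Q(z)$. It shows that the nonconstant map $Q$ has arbitrarily small nonzero periods, which is absurd.

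Therefore $\beta=0$, and $B_0=M$ by (6). The map $(L,M)$ has Zariski dense image in $C$, and
$$(f\times g)(L(w),M(w))=(L(\lambda w),M(\lambda w)).$$
So $(f\times g)(C)=C$. The present $f,g$ are iterates of the original maps, and hence $C$ is weakly periodic. This proves Theorem 3. ∎

## 5. Intersections of orbits

We use three classical finiteness theorems.

* **Faltings** [Fa]. A curve of genus at least two over a finitely generated field of characteristic zero has finitely many rational points.
* **Mordell–Lang** [Vo, Mc]. An irreducible curve in a complex semiabelian variety that has infinite intersection with a finitely generated subgroup is a translate of a connected algebraic subgroup.
* **The unit equation** [La]. For $c_1,c_2\in\mathbb C^*$, the equation $c_1s+c_2t=1$ has finitely many solutions with $s,t$ in a given finitely generated subgroup of $\mathbb C^*$.

### Proof of Theorem 2(a)

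Let $C$ be the curve. Its projections are finite, so both orbits are infinite. The set
$$S=\{(m,n):(f^m(x),g^n(y))\in C\}$$
is infinite, and each value of $m$ or of $n$ occurs in only finitely many of its elements.

*Case 1: $f,g$ are not both exceptional.* Choose a finitely generated field $K$ over which $f,g,C,x,y$ are defined. For every $N$, the curve $(f^N\times g^N)^{-1}(C)$ contains the infinitely many $K$-points
$$(f^{m-N}(x),g^{n-N}(y)),\qquad (m,n)\in S,\quad m,n\ge N.$$
Some irreducible component contains infinitely many of them. It is then defined over $K$, and has genus at most one by Faltings' theorem. By Theorem 3, $C$ is weakly periodic.

*Case 2: both maps are exceptional.* By [Mi2], there are groups $G_1,G_2$, each either $\mathbb G_m$ or an elliptic curve, and nonconstant morphisms $\pi_i:G_i\to\mathbb P^1$, through which $f$ and $g$ lift to affine self-maps of degree at least two. Such a self-map has a fixed point. After translating, we may therefore assume that the lifts are group endomorphisms $\alpha$ and $\beta$. We identify these with their derivatives, which are complex numbers of modulus greater than one.

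Each $\pi_i$ omits only finitely many points. After moving $x,y$ forward in their orbits, we can write $x=\pi_1(\xi)$ and $y=\pi_2(\eta)$. The points $\xi,\eta$ are not torsion, because the orbits are infinite.

Some irreducible curve $Z\subset(\pi_1\times\pi_2)^{-1}(C)$ contains $(\alpha^m\xi,\beta^n\eta)$ for all $(m,n)$ in an infinite subset $S'\subset S$. These points lie in the finitely generated group $\mathbb Z[\alpha]\xi\times\mathbb Z[\beta]\eta$. Hence $Z$ is a coset of a connected one-dimensional subgroup $H$, which surjects onto both factors.

Put $G=(G_1\times G_2)/H$. The induced maps $G_i\to G$ are isogenies. So $\alpha$ and $\beta$ belong to the number field $k=\operatorname{End}(G)\otimes\mathbb Q$, embedded in $\mathbb C$ by derivatives. In the $k$-vector space $V=G(\mathbb C)\otimes\mathbb Q$ we obtain
$$\alpha^m\bar\xi+\beta^n\bar\eta=\bar z\qquad((m,n)\in S').$$
Here $\bar\xi,\bar\eta\ne0$ are the images of $\xi,\eta$, and $\bar z$ is the image of $Z$.

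If $\bar z\ne0$, apply a linear form $V\to k$ that vanishes at none of $\bar\xi,\bar\eta,\bar z$. This gives a unit equation with infinitely many solutions, which is impossible. So $\bar z=0$.

Choose $(m,n)$ and $(m+a,n+b)$ in $S'$ with $a,b\ge1$. The two equations give $\alpha^a=\beta^b$. The endomorphism $\Phi=(\alpha^a,\beta^b)$ therefore has scalar derivative, so $\Phi(H)=H$. It sends one point of $Z$ into $Z$, so $\Phi(Z)=Z$. Hence $(f^a\times g^b)(C)=C$. ∎

This also proves Theorem 1.

### Proof of Theorem 2(b)

We may assume that $C$ is irreducible and that the set in question is infinite. If the $i$-th coordinate is constant on $C$, then $n_i$ is determined, and we discard that coordinate. So assume that all coordinates are nonconstant on $C$. The case $r=1$ is trivial.

For $i\ge2$, let $C_i$ be the projection of $C$ to the coordinates $(1,i)$. By part (a), after taking common multiples, there is $\mathbf a\in\mathbb Z_{>0}^r$ such that $(f_1^{a_1}\times f_i^{a_i})(C_i)=C_i$ for all $i\geq 2$. Put
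$$\Phi=f_1^{a_1}\times\dots\times f_r^{a_r},\qquad W=\{z:(z_1,z_i)\in C_i\text{ for all }i\ge2\}.$$
Then $\Phi(W)\subset W$, and the fibres of the first projection of $W$ have at most some fixed number $\delta$ of points. In particular, $C$ is an irreducible component of $W$.

Let $S_W$ be the set of $\mathbf n$ with $(f_i^{n_i}(x_i))_i\in W$. It is stable under adding $\mathbf a$, and each value of $n_1$ occurs at most $\delta$ times. So it meets at most $\delta a_1$ classes of $\mathbb Z^r/\mathbb Z\mathbf a$. It is therefore a finite union of rays $\{\mathbf m+k\mathbf a:k\ge0\}$.

Each ray corresponds to an infinite $\Phi$-orbit in $W$. All but finitely many points of this orbit lie on exactly one component of $W$, and that component is a curve. Since $\Phi$ is finite, it maps the component containing one such point onto the component containing the next. The sequence of components is thus eventually periodic, and so is membership in $C$. ∎

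### Proof of Corollary 4

The diagonal is not weakly periodic. By Theorem 3, there is $N$ such that all components of the curve $f^N(s)=g^N(t)$ have genus at least two.

By Faltings' theorem, this curve has finitely many $K$-points. So $E=f^N(\mathbb P^1(K))\cap g^N(\mathbb P^1(K))$ is finite. A common point of two $K$-rational orbits either lies in $E$ or is among the first $N$ points of one of the orbits. There are therefore at most $\#E+2N$ common points. This proves (a).

If $f^n=g^N\circ R$, we may increase $n$, changing $R$, so that $n\ge N$. Then $(f^{n-N},R)$ parametrizes a component of genus zero, a contradiction. This proves (b). ∎

## 6. Decompositions of iterates

For $f$ of degree $d$, put $Z_k=\{(s,t):f^k(s)=f^k(t)\}$. For $k\geq1$, call a component of $Z_k$ *new* if it is not contained in $Z_{k-1}$.

**Lemma 6.1.** *There is $k=k(d)\geq 1$ such that, for every non-exceptional $f$ of degree $d$, all new components of $Z_k$ have genus at least two.*

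*Proof.* First fix $f$. Let $\Gamma$ be a non-diagonal component of $Z_1$. It is non-fibral. If $(f^a\times f^b)(\Gamma)=\Gamma$, then computing the degree of this self-map from the two projections gives $d^a=d^b$. But $(f^a\times f^a)(\Gamma)$ is the diagonal. So $\Gamma$ is not weakly periodic.

The new components of $Z_k$ are the components of the finitely many curves $(f^{k-1}\times f^{k-1})^{-1}(\Gamma)$. By Theorem 3, they have genus at least two for large $k$.

To make $k$ uniform, let $\mathcal B_k\subset\operatorname{Rat}_d$ be the set of non-exceptional $f$ for which $Z_k$ has a new component of genus at most one. This set is constructible, by Chevalley's theorem and the following two facts.

* The irreducible curves of a given bidegree and of genus at most one form a constructible subset of their linear system.
* The exceptional maps form a constructible subset of $\operatorname{Rat}_d$. Indeed, they are the self-coverings of orbifolds of signature $(\infty,\infty)$, $(2,2,\infty)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$ or $(2,2,2,2)$; see [Mi2].

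The sets $\mathcal B_k$ decrease, and their intersection is empty by the first part of the proof. If none were empty, their Zariski closures would stabilize at a nonempty closed set $W$. Each $\mathcal B_k$ would then contain a dense open subset of $W$, contradicting Baire's theorem. So some $\mathcal B_k$ is empty. ∎

**Lemma 6.2.** *Let $f$ be non-exceptional of degree $d$, and let $k=k(d)$. If $f^n=A\circ B$ and $\deg A\ge d^{2k}$, then $A=f\circ A'$ and $f^{n-1}=A'\circ B$ for some $A'\in\mathbb C(z)$.*

*Proof.* Note that $n\ge2k$ and $\deg B\le d^{n-2k}$. The curve $B(s)=B(t)$ is contained in $Z_n$. Suppose one of its components $W$ is not contained in $Z_{n-1}$. Let $a,b$ be the degrees of its first and second projections. Since $b\le\deg B$, the genus formula on $\mathbb P^1\times\mathbb P^1$ gives
$$\operatorname{genus}(W)\le(a-1)(b-1)<a\,d^{n-2k}.$$

The map $f^{n-k}\times f^{n-k}$ sends $W$ onto a new component $\Gamma$ of $Z_k$. The first projection of $\Gamma$ has degree at most $d^k$. Hence $W\to\Gamma$ has degree at least $a\,d^{n-k}/d^k$. Since $\Gamma$ has genus at least two, Riemann–Hurwitz gives
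$$\operatorname{genus}(W)-1\ge a\,d^{n-2k},$$
a contradiction.

So $f^{n-1}$ is constant on the fibres of $B$, and therefore $f^{n-1}=A'\circ B$ for some rational function $A'$. Then $A\circ B=f\circ A'\circ B$, and so $A=f\circ A'$. ∎

### Proof of Theorem 5

Repeated use of Lemma 6.2 gives
$$A=f^i\circ A_0,\qquad f^{n-i}=A_0\circ B,\qquad\deg A_0<d^{2k(d)}.$$
We finish as in [P1], using the following theorem of Pakovich ([P2]; see [P1, Theorem 4.1]). If $f^m=A_0\circ B$, then $B=B_0\circ f^j$ and $A_0\circ B_0=f^{m-j}$ for some rational function $B_0$ and some $0\le j\le m$, where $m-j$ is bounded in terms of $\deg f$ and $\deg A_0$ alone.

Apply this with $m=n-i$. Since $\deg A_0$ is bounded in terms of $d$, so is $n-i-j$. ∎
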